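\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dk}{\,\frac{dk}{(2\pi)^d}}
\newcommand{\Ls}{L^{\mathrm s}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Multispecies ASEP beyond the ring]{Long-range correlations and non-Gibbsianness of the multispecies ASEP beyond the ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the stationary state of the multispecies asymmetric simple exclusion process on $\Z^d$, for an arbitrary finite-range jump kernel with nonzero drift. No integrability is assumed. In every dimension, as soon as there are two species, the state is neither a Gibbs measure nor the single-site image of one. In particular it has no product formula built from finite positive tensors. For $d\ge2$ and sufficiently many species we prove that its correlations are not absolutely summable, as the physics literature predicts for driven conservative systems. When the asymmetry lies along one axis, this holds for any two species, and we determine the large-scale state completely. It is an explicit Gaussian field whose correlations form a one-sided parabolic wake decaying with exponent $(d+1)/2$.
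\end{abstract}

\maketitle

\section{Introduction}

The multispecies asymmetric simple exclusion process (ASEP) is one of the few driven systems whose stationary state is both nontrivial and exactly known. For nearest-neighbor hopping on a ring, that state is given by matrix products \cite{DJLS,PEM,CDW} and by multiline queues \cite{FM,Ma,CMW}. Kuniba, Okado and Scrimshaw \cite{KOS} unified the two descriptions through an oscillator-valued five vertex model. These constructions rest on the integrability of the nearest-neighbor chain. Once longer jumps or a second spatial direction are allowed, no formula is available.

There is a long-standing prediction for what should happen then. Garrido, Lebowitz, Maes and Spohn \cite{GLMS} and Grinstein, Lee and Sachdev \cite{GLS} argued that anisotropic conservative dynamics without detailed balance generically produce long-range correlations in dimension $d\ge2$. The single-species ASEP is an exception, since Bernoulli measures are stationary for it. For two oppositely driven species, linearized field theories predict correlations of order $|x|^{-(d+1)/2}$ along the drive \cite{KSZ,PBDO}.

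In this paper we treat the $n$-species ASEP on $\Z^d$ with any finite-range kernel of nonzero drift. The asymmetry is fixed and need not be small. We prove the following.
\begin{itemize}
\item For every kernel and every $d\ge2$, the stationary correlations are not absolutely summable when the number of species is large enough, or is a continuum (Theorem~\ref{th:lr} and Corollary~\ref{co:lr}).
\item If the asymmetry lies along one axis, this holds for all $n\ge2$ and all densities. We compute the singular part of the structure factor and prove a Gaussian scaling limit for all species jointly (Theorem~\ref{th:gauss}). The predicted wake follows (Corollary~\ref{co:wake}). The plane is included, although the dynamics is superdiffusive there \cite{LQSY}.
\item For every kernel, every $d\ge1$ and every $n\ge2$, the stationary state is neither Gibbs nor hidden Gibbs (Theorem~\ref{th:gibbs}). Hence no finite positive tensor can replace the oscillators of \cite{KOS} (Corollary~\ref{co:tensor}).
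\end{itemize}

The multispecies process is a coupling of single-species processes, which we call its levels. Each level is Bernoulli, so the nontrivial structure lies in the correlations between levels. Two effects compete. Different levels carry their fluctuations at different velocities, which destroys correlations. They are also driven by the same clocks, which creates correlations. The first effect cannot act on waves perpendicular to the drift. To show that the second survives for an arbitrary kernel, we compute exactly the covariance of each level with one functional of the clocks. Many mutually uncorrelated fields cannot all be strongly correlated with the same variable.

The closest rigorous results known to us concern either one dimension or one species. Speer \cite{Sp} showed from the matrix product solution that the two-species totally asymmetric chain is not Gibbsian. Ferrari and Gernholt \cite{FG} proved decoupling of its levels from the queueing construction. Chang, Landim and Olla \cite{CLO} found the equilibrium fluctuations of a single species for $d\ge3$. We use standard tools: Liggett's coupling \cite{Li}, applied to second class particles as in \cite{FKS}, and the forward--backward martingale estimate \cite{CLO,KLO}. Section~\ref{sec:gibbs} is inspired by the observation of T\'oth and Valk\'o \cite{TV} that the thermodynamic entropy of a system with product stationary states is conserved by smooth Euler flows.

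The paper is organized as follows. Section~\ref{sec:model} defines the model and its stationary state. Section~\ref{sec:sf} derives an approximate formula for the structure factor. Section~\ref{sec:lr} proves long-range correlations for general kernels, and Section~\ref{sec:axial} treats axial asymmetry. Section~\ref{sec:gibbs}, which depends only on Section~\ref{sec:model}, rules out local product formulas. Section~\ref{sec:cr} states what remains open.

\section{Multispecies ASEP}\label{sec:model}

\subsection{Definition of $n$-ASEP on $\Z^d$}
Fix a finitely supported function $p\colon\Z^d\setminus\{0\}\to[0,\infty)$. We assume throughout that its support generates the group $\Z^d$ and that
\[
m=\sum_z z\,p(z)\neq0 .
\]
Attach to each pair $(x,z)$ an independent Poisson clock $N_{x,z}$ of rate $p(z)$. A configuration is $\sigma\in\{0,\ldots,n\}^{\Z^d}$, where $0$ denotes a vacancy. When $N_{x,z}$ rings, $\sigma_x$ and $\sigma_{x+z}$ are exchanged if $\sigma_x>\sigma_{x+z}$.

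We call $p$ \emph{axial} if $p(z)=p(-z)$ for all $z\notin\Z e_1$. In that case $m=be_1$ with $b\ne0$.

\begin{example}\label{ex:nn}
Let $p(e_1)=1$, $p(-e_1)=t\in[0,1)$ and $p(\pm e_j)=\gamma>0$ for $2\le j\le d$. This kernel is axial with $b=1-t$. For $d=1$ it gives the model of \cite{KOS}. For $d\ge2$ it gives parallel copies of that model which exchange particles at rate $\gamma$.
\end{example}

It is convenient to treat all $n$ at once. Give each site a label $U_x\in[0,1]$, and let $N_{x,z}$ exchange $U_x$ and $U_{x+z}$ if $U_x<U_{x+z}$. The \emph{level}
\[
\eta^\rho_x=\mathbf 1\{U_x\le\rho\}
\]
is a single-species ASEP. For $0<\rho_1<\cdots<\rho_n<1$, the sum $\sigma_x=\sum_i\eta^{\rho_i}_x$ is the $n$-ASEP. We write $\nu_\rho$ for the Bernoulli measure of density $\rho$, which is stationary for one species \cite[Ch.~VIII]{Li}.

\subsection{Stationary states}
The following is standard in substance. We include a proof because we need it under our weak irreducibility assumption.

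\begin{proposition}\label{pr:mu}
There is a unique translation invariant stationary law $\mu$ of $U$ under which each $\eta^\rho$ has law $\nu_\rho$. It is ergodic under translations. Its image $\mu_n$ under $U\mapsto\sigma$ is the unique translation invariant stationary law of the $n$-ASEP with levels distributed as $\nu_{\rho_1},\ldots,\nu_{\rho_n}$.
\end{proposition}

\begin{proof}
Let $\eta,\eta'$ be jointly translation invariant, each with law $\nu_\rho$, where $0<\rho<1$. Run them with the same clocks. We claim that $\delta(s)=\PP(\eta_0(s)\ne\eta'_0(s))$ tends to $0$.

Each site is full (occupied in both), empty (in both), or a discrepancy with sign $\eta_x-\eta'_x$. A ring never increases the number of discrepancies, and $N_{x,z}$ annihilates opposite discrepancies at $x$ and $x+z$. So $\delta$ is nonincreasing. Let $\nu$ be a limit point of the time-averaged laws. It is stationary, has marginals $\nu_\rho$, and has disagreement probability $\lim\delta(s)$. Under $\nu$, opposite discrepancies are never adjacent in the graph with edges $\{x,x+z\}$, $p(z)>0$.

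Suppose that opposite discrepancies occur at $x$ and $y$ with positive $\nu$-probability, with their graph distance $j\ge2$ minimal. Let $x'$ follow $x$ on a shortest path to $y$. Assume $x'=x+z$ with $p(z)>0$; the other case follows by exchanging particles and holes. Let $x''$ be the first site among $x+z,x+2z,\ldots$ that is not full. Ringing the clocks along this segment, starting from the far end, carries the content of $x''$ to $x'$. If that content is a discrepancy, it is opposite to the one at $x$ or to the one at $y$. If it is empty, one more ring moves the discrepancy from $x$ to $x'$. By stationarity, each case contradicts the minimality of $j$. Thus $\eta$ and $\eta'$ are $\nu$-almost surely ordered. They have the same density, so they are equal, and the claim follows.

For existence, start from independent uniform labels and take a limit point of time averages. For uniqueness, run two stationary laws with the same clocks and apply the claim to each level. Finally, run $\mu$ together with independent uniform labels. At any fixed time the second process is a factor of an i.i.d.\ field, hence ergodic. By the claim, any finite set of its levels eventually agrees with that of the first process outside a set of sites of arbitrarily small density. Hence spatial averages of local functions of the levels are $\mu$-almost surely constant.
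\end{proof}

\begin{remark}\label{re:torus}
On a finite torus with fixed particle content, each level is uniformly distributed in stationarity. By uniqueness, translation invariant stationary states on growing tori, with level densities tending to $\rho_1,\ldots,\rho_n$, converge locally to $\mu_n$. For Example~\ref{ex:nn} with $d=1$, the law $\mu$ is the limit studied in \cite{Ma}.
\end{remark}

\section{The structure factor}\label{sec:sf}

\subsection{Density fields}
In Sections \ref{sec:sf}--\ref{sec:axial} the process is stationary with law $\mu$, and $C$ denotes a constant depending only on $p$. Put $\chi_\rho=\rho(1-\rho)$ and $\phi_x=\eta_x^\rho-\rho$. For a complex $f\in\ell^1(\Z^d)$ define
\[
Y^\rho(f)=\sum_xf(x)\phi_x,\qquad \nabla_zf(x)=f(x+z)-f(x),\qquad \hat f(k)=\sum_xf(x)e^{-ik\cdot x}.
\]
A subscript on $Y$ indicates time. Norms are $\ell^2$ or $L^2$ norms unless marked otherwise. Since $\|Y^\rho(f)\|^2=\chi_\rho\|f\|^2$, the covariance
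\[
\Gamma_{\rho\rho'}(x)=\Cov(\eta_0^\rho,\eta_x^{\rho'})
\]
has a Fourier transform $S_{\rho\rho'}$ with $|S_{\rho\rho'}|\le1/4$. This is the \emph{structure factor}, and
\[
\E\bigl[Y^\rho(f)\overline{Y^{\rho'}(g)}\bigr]=\int_{[-\pi,\pi]^d}\hat f\,\overline{\hat g}\,S_{\rho\rho'}\dk .
\]
If $\Gamma_{\rho\rho'}$ is absolutely summable, then $S_{\rho\rho'}$ is continuous.

To obtain pointwise statements we will \emph{concentrate $f$ at $k$}. This means that we take $\|f\|=1$, with $\hat f$ a rescaled smooth bump whose support shrinks to $k$. By Lebesgue's differentiation theorem, the integral above with $g=f$ then tends to $S_{\rho\rho'}(k)$ for almost every $k$.

\subsection{Linearization}
Define
\[
\lambda(k)=\sum_zp(z)(1-\cos k\cdot z),\qquad v(k)=\sum_zp(z)\sin k\cdot z=m\cdot k+O(|k|^3).
\]
On $[-\pi,\pi]^d$, $\lambda(k)$ is comparable to $|k|^2$. Let $G_\rho$ be the generator of the random walk with jump rates $(1-\rho)p(z)+\rho p(-z)$. It is the Fourier multiplier $-\lambda+i(1-2\rho)v$.

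Let $\ell(T)$ equal $\sqrt{1+T}$ for $d=1$, $\log(3+T)$ for $d=2$, and $1$ for $d\ge3$. Set
\begin{equation}\label{eq:r}
r(k,T)^2=
\begin{cases}
T\,\ell(T)\,k_1^2&\text{if $p$ is axial},\\
T\bigl(|k|^2+\ell(T)\,v(k)^2\bigr)&\text{otherwise}.
\end{cases}
\end{equation}

\begin{lemma}[Linearization]\label{le:lin}
Let $T>0$ and $f_s=e^{(T-s)G_\rho}f$. Then
\begin{equation}\label{eq:duh}
Y_T^\rho(f)=Y_0^\rho(f_0)+M^\rho(f)+R^\rho(f),
\end{equation}
where
\[
M^\rho(f)=\sum_{x,z}\int_0^T\nabla_zf_s(x)\,\bigl[\eta^\rho_x(1-\eta^\rho_{x+z})\bigr](s-)\,\bigl(dN_{x,z}(s)-p(z)ds\bigr)
\]
and
\[
\|R^\rho(f)\|^2\le C\int|\hat f(k)|^2\,r(k,T)^2\,dk .
\]
The second expression in \eqref{eq:r} is also a valid bound for axial $p$.
\end{lemma}

\begin{proof}
Let $L$ be the generator of one level, and put $a(z)=(p(z)-p(-z))/2$. From
\[
\eta_x(1-\eta_{x+z})=\chi_\rho+(1-\rho)\phi_x-\rho\phi_{x+z}-\phi_x\phi_{x+z}
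\]
we obtain
\[
LY^\rho(f)=Y^\rho(G_\rho f)-V(f),\qquad V(f)=\sum_{x,z}a(z)\nabla_zf(x)\,\phi_x\phi_{x+z}.
\]
Dynkin's formula gives \eqref{eq:duh}, with $R^\rho(f)=-\int_0^TV(f_s)\,ds$ evaluated along the process.

The adjoint $L^*$ in $L^2(\nu_\rho)$ is the ASEP generator with kernel $p(-z)$. So $\Ls=(L+L^*)/2$ generates symmetric exclusion. It preserves the closed span $\mathcal H$ of the products $\phi_x\phi_y$, $x\ne y$, and acts there as the bounded generator of two stirred particles.

Let $H_s\in\mathcal H$ be differentiable in $s$. Its Dynkin martingales for the process and for the time-reversed process each have variance $2\int_0^T\langle H_s,-\Ls H_s\rangle ds$. Their sum is $-2\int_0^T\Ls H_s\,ds$. Therefore
\[
\Bigl\|\int_0^T\Ls H_s\,ds\Bigr\|^2\le2\int_0^T\langle H_s,-\Ls H_s\rangle\,ds .
\]
This holds first for local $H_s$, and then in general by continuity. Taking $H_s=(T^{-1}-\Ls)^{-1}V(f_s)$ yields
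\begin{equation}\label{eq:kv}
\|R^\rho(f)\|^2\le4\int_0^T\|V(f_s)\|_T^2\,ds,\qquad \|V\|_T^2:=\langle V,(T^{-1}-\Ls)^{-1}V\rangle .
\end{equation}

For fixed nonzero $z,z'$ we claim that
\begin{equation}\label{eq:two}
\Bigl\|\sum_xg(x)\phi_x\phi_{x+z}\Bigr\|_T^2\le C\ell(T)\|g\|^2,\qquad
\Bigl\|\sum_xg(x)(\phi_x\phi_{x+z}-\phi_x\phi_{x+z'})\Bigr\|_T^2\le C\|g\|^2 .
\end{equation}
Let $V$ be the first sum. By Schur's test, $\langle V,e^{s\Ls}V\rangle\le\|g\|^2\pi_s$. Here $\pi_s$ is the probability that two stirred particles started at $0$ and $z$ differ by $\pm z$ at time $s$. The function $2\cdot\mathbf1\{x=y\}+\mathbf 1\{x-y=\pm z\}$ is symmetric and positive definite. By Liggett's inequality \cite[Prop.~VIII.1.7]{Li}, its expectation under stirring is at most its expectation under independent walks. Thus $\pi_s\le C(1+s)^{-d/2}$, and integration against $e^{-s/T}$ gives the first bound.

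For the second bound, join $\{0,z\}$ to $\{0,z'\}$ by a finite path of stirring moves. Telescoping along its translates and applying Cauchy--Schwarz bounds the inner product of the second sum with any $H\in\mathcal H$ by $C\|g\|\langle H,-\Ls H\rangle^{1/2}$. This proves the claim.

If $p$ is axial, only $z\in\Z e_1$ occur in $V(f)$, and we apply the first bound to each term. In general, replace each $\phi_x\phi_{x+z}$ in $V(f)$ by $\phi_x\phi_{x+e_1}$. The second bound controls the error. The first controls what remains, whose coefficient $\sum_za(z)\nabla_zf$ has Fourier transform $iv\hat f$. Since $|\hat f_s|\le|\hat f|$, the lemma follows from \eqref{eq:kv}.
\end{proof}

\subsection{Balance between noise and transport}
Let $\rho\le\rho'$. The clock $N_{x,z}$ moves both levels exactly when $U_x\le\rho$ and $U_{x+z}>\rho'$. Accordingly, put
\[
\kappa_z=\mu(U_0\le\rho,\ U_z>\rho'),\qquad
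A(k)=2\sum_zp(z)\kappa_z(1-\cos k\cdot z),\qquad
\zeta(k)=2\lambda(k)-2i(\rho'-\rho)v(k).
\]
The bracket of the two martingales in \eqref{eq:duh} gives
\begin{equation}\label{eq:mm}
\E\bigl[M^\rho(f)\overline{M^{\rho'}(g)}\bigr]=\int\hat f\,\overline{\hat g}\;\frac{A}{\zeta}\,(1-e^{-\zeta T})\dk .
\end{equation}

\begin{proposition}[Approximate formula for the structure factor]\label{pr:sf}
For almost every $k$,
\[
\Bigl|S_{\rho\rho'}(k)-\frac{A(k)}{\zeta(k)}\Bigr|\le C\,r\bigl(k,|\zeta(k)|^{-1}\bigr).
\]
\end{proposition}

\begin{proof}
Move $R$ to the left side of \eqref{eq:duh} for both levels, and take the covariance. The martingales are orthogonal to the variables at time $0$. Concentrating $f$ at $k$ and using \eqref{eq:mm}, we get
\[
S_{\rho\rho'}=e^{-\zeta T}S_{\rho\rho'}+\frac A\zeta(1-e^{-\zeta T})+O(r+r^2),\qquad r=r(k,T).
\]
Choose $T=|\zeta(k)|^{-1}$. Then $\zeta T$ lies on the right half of the unit circle, so $|1-e^{-\zeta T}|$ is bounded below. Since $|S_{\rho\rho'}|\le 1/4$ and $|A/\zeta|\le1$, the term $r^2$ can be dropped.
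\end{proof}

\section{Long-range correlations}\label{sec:lr}

Let $\varpi$ be a probability measure on $(0,1)$. Put
\[
\Phi_x=\int\eta_x^\rho\,\varpi(d\rho),\qquad \bar\chi=\int\chi_\rho\,\varpi(d\rho),
\]
and let $S_\varpi$ be the Fourier transform of $\Cov(\Phi_0,\Phi_x)$. Lebesgue measure gives $\Phi_x=1-U_x$. The uniform measure on $\{\rho_1,\ldots,\rho_n\}$ gives $\Phi_x=\sigma_x/n$. In the next theorem a null set of $k$ is disregarded.

\begin{theorem}[Discontinuity of the structure factor]\label{th:lr}
\leavevmode
\begin{enumerate}
\item[(i)] For every $d\ge1$ and $\theta>0$,
\[
\limsup_{k\to0,\ |m\cdot k|\ge\theta|k|}S_\varpi(k)\le\frac14\sum_\rho\varpi(\{\rho\})^2 .
\]
\item[(ii)] For $d\ge2$ there is $c_0>0$, depending only on $p$, such that
\[
\liminf_{k\to0,\ |m\cdot k|\le|k|^2}S_\varpi(k)\ge c_0\,\bar\chi^{\,4}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Let $\rho<\rho'$. For small $k$ in the cone, $|\zeta(k)|\ge(\rho'-\rho)\theta|k|$. Hence $A/\zeta=O(|k|)$, and
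\[
r(k,|\zeta|^{-1})^2=O\bigl(|k|\,\ell(1/|k|)\bigr).
\]
Both tend to $0$, so $S_{\rho\rho'}(k)\to0$ by Proposition~\ref{pr:sf}. Now integrate over $\varpi\otimes\varpi$, using $|S_{\rho\rho'}|\le1/4$ and dominated convergence. Only the diagonal contributes.

(ii) Consider the following functional of the clocks, which does not depend on the level:
\[
W=\sum_{x,z}\nabla_zf(x)\bigl(N_{x,z}(T)-p(z)T\bigr).
\]
Writing $\Lambda$ for the Fourier multiplier $\lambda$, we have $\E|W|^2=2T\langle f,\Lambda f\rangle$.

We compute the covariance of $W$ with $Y_T^\rho(f)$ exactly. Let $\eta^{x\to x+z}$ be the result of a ring of $N_{x,z}$. Since $\nu_\rho$ is invariant under transpositions, every $F\in L^2(\nu_\rho)$ satisfies
\[
\nu_\rho\bigl[F(\eta^{x\to x+z})-F(\eta)\bigr]=\nu_\rho\bigl[(\phi_{x+z}-\phi_x)F\bigr].
\]
By Mecke's formula for Poisson processes, the covariance of $Y_T^\rho(f)$ with $N_{x,z}(T)$ is $p(z)$ times the integral over $s$ of the mean effect of an extra ring at time $s$. By the Markov property, that effect is the expression above with $F=e^{(T-s)L}Y^\rho(f)$. Moreover,
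\[
\sum_{x,z}p(z)\nabla_zf(x)(\phi_{x+z}-\phi_x)=2Y^\rho(\Lambda f).
\]
We conclude that
\begin{equation}\label{eq:resp}
\E\bigl[Y^\rho_T(f)\overline W\bigr]=2\int_0^T\E\bigl[Y_s^\rho(f)\overline{Y_0^\rho(\Lambda f)}\bigr]\,ds .
\end{equation}

Fix a small $k$ with $|m\cdot k|\le|k|^2$, so that $|v(k)|\le C|k|^2$. Let $T=\tau/\lambda(k)$ with $0<\tau\le1$, and concentrate $f$ at $k$. Apply Lemma~\ref{le:lin} with horizon $s\le T$. The three terms
\[
Y_0^\rho\bigl((e^{sG_\rho}-1)f\bigr),\qquad M^\rho(f),\qquad R^\rho(f)
\]
have norms at most $C\tau$, $C\sqrt\tau$ and $C\sqrt{\tau(1+\ell(T)|k|^2)}$. As $\ell(T)|k|^2\le C$, there is $C_1\ge1$, independent of $\rho$ and $k$, with
\[
\|Y_s^\rho(f)-Y_0^\rho(f)\|\le C_1\sqrt\tau\qquad(0\le s\le T).
\]
In the limit of concentration, the real part of \eqref{eq:resp} is therefore at least $2\tau(\chi_\rho-C_1\sqrt\tau/2)$, while $\E|W|^2\to2\tau$.

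Integrate over $\varpi$ and choose $\sqrt\tau=\bar\chi/C_1$. The Cauchy--Schwarz inequality gives
\[
2\tau\,S_\varpi(k)\ge(\tau\bar\chi)^2,
\]
that is, $S_\varpi(k)\ge\bar\chi^{\,4}/(2C_1^2)$.
\end{proof}

\begin{corollary}[Long-range correlations for every kernel]\label{co:lr}
Let $d\ge2$. Then
\[
\sum_{x\in\Z^d}|\Cov(U_0,U_x)|=\infty .
\]
For every $\alpha>0$ there is $n_0=n_0(p,\alpha)$ such that
\[
\sum_{x\in\Z^d}|\Cov(\sigma_0,\sigma_x)|=\infty
\]
whenever $n\ge n_0$ and $\rho_1,\ldots,\rho_n\in[\alpha,1-\alpha]$.
\end{corollary}

\begin{proof}
Summability would make $S_\varpi$ continuous at $0$. Both regions in Theorem~\ref{th:lr} meet every neighborhood of $0$ in positive measure, provided $\theta<|m|$. The upper bound in (i) is $0$ for $U$ and $1/(4n)$ for $\sigma/n$. The lower bound in (ii) is positive and independent of $n$.
\end{proof}

\begin{remark}
Part (i) also shows that the variance of $\sum_{x\in Q}U_x$ over a large cube $Q$ is $o(|Q|)$. Indeed, the Fej\'er kernel of $Q$ concentrates at $k=0$, and its limiting mass outside the cone tends to $0$ with $\theta$. The labels are thus hyperuniform on cubes, although every level is an independent field.
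\end{remark}

\section{Axial asymmetry and the Gaussian limit}\label{sec:axial}

In this section $d\ge2$ and $p$ is axial. Write $k_\perp=(0,k_2,\ldots,k_d)$, and similarly $x_\perp$. For $\rho\le\rho'$ define
\[
D=\frac12\sum_zp(z)\,z\otimes z,\qquad K=\frac12\sum_zp(z)\kappa_z\,z\otimes z,
\]
and
\begin{equation}\label{eq:sinf}
S^\infty_{\rho\rho'}(k)=\frac{k_\perp\cdot Kk_\perp}{k_\perp\cdot Dk_\perp-ib(\rho'-\rho)k_1}.
\end{equation}
For $\rho=\rho'$ this is the constant $\chi_\rho$.

\begin{lemma}\label{le:pos}
If $0<\rho\le\rho'<1$ and $k_\perp\ne0$, then $k_\perp\cdot Kk_\perp>0$.
\end{lemma}

\begin{proof}
Let $z\notin\Z e_1$ with $p(z)>0$. Almost surely the line $\Z z$ contains a label at most $\rho$ and a label exceeding $\rho'$. Since $p(-z)>0$ too, any two neighboring labels on this line can be exchanged. So with positive probability those two labels occupy $0$ and $z$ at time $1$. By stationarity $\kappa_z>0$. The projections $z_\perp$ of such steps span the transverse hyperplane.
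\end{proof}

The natural scaling is parabolic. For a Schwartz function $F$ on $\R^d$, put
\[
F^\eps(x)=\eps^{(d+1)/2}F(\eps^2x_1,\eps x_2,\ldots,\eps x_d).
\]

\begin{theorem}[Large-scale form of the stationary state]\label{th:gauss}
\leavevmode
\begin{enumerate}
\item[(i)] Let $0<\rho<\rho'<1$. Uniformly in $k_\perp$, for almost every $k$ with $|k_1|$ small,
\[
S_{\rho\rho'}(k)=\frac{A(k)}{\zeta(k)}+O\Bigl(\sqrt{|k_1|\,\ell(1/|k_1|)}\Bigr).
\]
In particular $\Gamma_{\rho\rho'}$ is not absolutely summable.
\item[(ii)] Let $\rho_1<\cdots<\rho_n$, and let $F_1,\ldots,F_n$ be real Schwartz functions. As $\eps\to0$, the vector $\bigl(Y^{\rho_i}(F_i^\eps)\bigr)_{1\le i\le n}$ converges in law to a centered Gaussian vector with covariances
\[
\int_{\R^d}\hat F_i\,\overline{\hat F_j}\;S^\infty_{\rho_i\rho_j}\dk\qquad(i\le j).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Here $v(k)=bk_1+O(|k_1|^3)$, so $|\zeta(k)|\ge(\rho'-\rho)|bk_1|$ for small $k_1$. The formula follows from Proposition~\ref{pr:sf} and the first case of \eqref{eq:r}. It implies that
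\begin{equation}\label{eq:conv}
S_{\rho\rho'}(\eps^2k_1,\eps k_2,\ldots,\eps k_d)\longrightarrow S^\infty_{\rho\rho'}(k)
\end{equation}
boundedly and locally in measure. By Lemma~\ref{le:pos} the limit is not constant. Hence $S_{\rho\rho'}$ is not continuous at $0$.

(ii) By linearity it suffices to treat $Z=\sum_iY^{\rho_i}(F_i^\eps)$. Since $\|Y^\rho(F^\eps)\|^2\to\chi_\rho\|F\|^2$, we may assume that each $\hat F_i$ is smooth with compact support. By Poisson summation, $\widehat{F_i^\eps}$ is then supported where $|k_1|\le C'\eps^2$ and $|k_\perp|\le C'\eps$. Here and below $C'$ may depend on the $F_i$.

Apply \eqref{eq:duh} with $T=\tau\eps^{-2}$. The remainders satisfy
\[
\|R^{\rho_i}(F_i^\eps)\|^2\le C'\tau\eps^2\ell(T)\to0 .
\]
The variance of the $i$th initial term tends to
\[
\chi_{\rho_i}\int|\hat F_i|^2e^{-2\tau k_\perp\cdot Dk_\perp}\dk,
\]
which vanishes as $\tau\to\infty$. It remains to study $M=\sum_iM^{\rho_i}(F_i^\eps)$.

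Write $f_{i,s}=e^{(T-s)G_{\rho_i}}F_i^\eps$. This semigroup contracts the supremum norm, so the jumps of $M$ are $O(\eps^{(d+1)/2})$. The predictable quadratic variation of $M$ is a finite linear combination, over $i\le j$ and $z$, of the terms
\[
\int_0^T\sum_xw_s(x)B_x(s)\,ds,\qquad
w_s=\nabla_zf_{i,s}\,\nabla_zf_{j,s},\qquad B_x=\mathbf 1\{U_x\le\rho_i,\ U_{x+z}>\rho_j\}.
\]
The Fourier support gives $\|w_s\|_1\le C'\eps^2$ and $\|\nabla_ew_s\|_1\le C'\eps^3$ for each unit vector $e$.

Let $\bar B^{h}$ be the average of $B$ over a cube of side $h$. Replacing $B$ by such local averages and using stationarity, we see that each term differs from its mean, in $L^1$, by at most
\[
C'\tau\bigl(h\eps+\E|\bar B^h-\E B_0|\bigr).
\]
By the ergodicity in Proposition~\ref{pr:mu}, this tends to $0$ as $\eps\to0$ and then $h\to\infty$.

The mean is given by \eqref{eq:mm}. Its $(i,j)$ entry tends to
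\[
\int\hat F_i\,\overline{\hat F_j}\;S^\infty_{\rho_i\rho_j}\Bigl(1-e^{-2\tau(k_\perp\cdot Dk_\perp-ib(\rho_j-\rho_i)k_1)}\Bigr)\dk .
\]
So the jumps of $M$ vanish uniformly and its predictable quadratic variation converges in probability to a constant. By the martingale central limit theorem \cite[Ch.~VIII, \S3]{JS}, $M$ is asymptotically Gaussian with this variance. Letting $\tau\to\infty$ completes the proof.
\end{proof}

For the model of Example~\ref{ex:nn}, the limit depends on the unknown measure through a single number. Uniqueness of $\mu$ and lattice symmetry show that $\kappa_z$ has the same value $\kappa>0$ for all transverse unit vectors $z$. In the two-species process, $\kappa$ is the probability that a given transverse bond has a first class particle at one prescribed end and a vacancy at the other. Let
\[
\beta=(1-t)(\rho'-\rho),\qquad h_s(y)=(4\pi\gamma s)^{-(d-1)/2}e^{-|y|^2/(4\gamma s)} .
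\]

\begin{corollary}[The wake]\label{co:wake}
Consider Example~\ref{ex:nn} with $d\ge2$ and $0<\rho<\rho'<1$. For every smooth $H$ with compact support in $\{x_1\ne0\}$,
\[
\lim_{\eps\to0}\sum_x\Gamma_{\rho\rho'}(x)H(\eps^2x_1,\eps x_\perp)=\int_{\R^d}\Gamma^\infty(x)H(x)\,dx .
\]
Here $\Gamma^\infty(x)=0$ for $x_1>0$, and
\[
\Gamma^\infty(x)=\frac\kappa\beta\Bigl(\frac{d-1}{2s}-\frac{|x_\perp|^2}{4\gamma s^2}\Bigr)h_s(x_\perp),\qquad s=-\frac{x_1}\beta,\qquad\text{for }x_1<0 .
\]
Consequently $\sum_{|x|\le R}|\Gamma_{\rho\rho'}(x)|\ge c\log R$ for some $c>0$ and all large $R$.
\end{corollary}

\begin{proof}
By Poisson summation and \eqref{eq:conv}, the sum tends to $\int S^\infty_{\rho\rho'}(k)\hat H(-k)\dk$. In this model
\[
S^\infty_{\rho\rho'}(k)=\frac{\kappa\gamma|k_\perp|^2}{\gamma|k_\perp|^2-i\beta k_1}
=\kappa\int_0^\infty e^{i\beta k_1s}\bigl(-\partial_se^{-s\gamma|k_\perp|^2}\bigr)\,ds .
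\]
Fourier inversion gives $-(\kappa/\beta)\,\partial_sh_s(x_\perp)$ at $s=-x_1/\beta$, which is $\Gamma^\infty$. For the last claim, take $H$ supported in $\{-2<x_1<-1\}$ with $\int\Gamma^\infty H\ne0$, and sum over $\eps^{-2}=2^j$.
\end{proof}

On the axis, $\Gamma^\infty$ is proportional to $|x_1|^{-(d+1)/2}$. Its transverse profile is the Laplacian of a Gaussian. These are the exponent and the shape predicted for driven mixtures in \cite{KSZ,PBDO}, and here they appear for arbitrarily small $\gamma>0$.

\section{Absence of a local product formula}\label{sec:gibbs}

\subsection{Decoupled measures}
We return to a general kernel and allow any $d\ge1$. The following is a case of Pfister's asymptotic decoupling \cite{Pf}.

\begin{definition}
A translation invariant measure $\nu$ on $\{0,\ldots,n\}^{\Z^d}$ is \emph{decoupled} if there are finite numbers $c(h)=o(h^d)$, $h\ge1$, such that
\[
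e^{-c(h)}\nu(E)\nu(E')\le\nu(E\cap E')\le e^{c(h)}\nu(E)\nu(E')
\]
whenever $E$ depends on a cube of side $h$ and $E'$ depends on its complement.
\end{definition}

Every translation invariant Gibbs measure on a finite alphabet, with an absolutely summable interaction, is decoupled. This is because a change of boundary condition alters the energy in a cube by $o(h^d)$. The property is also preserved by single-site maps between alphabets. So it holds for \emph{hidden Gibbs} measures, the single-site images of Gibbs measures.

We will use the Euler limit of one species in the smooth regime. Let $r$ be a smooth $1$-periodic function with values in $(0,1)$. Suppose that $s>0$ satisfies $J(a):=1-2m_1sr'(a)>0$ for all $a$. The smooth solution of Burgers' equation is then given by
\begin{equation}\label{eq:char}
r_s\bigl(a+m_1s(1-2r(a))\bigr)=r(a).
\end{equation}
Start the ASEP from the product measure with density $r(x_1/N)$ at $x$. For every local function $g$ and every continuous $H$, with $\tau_x$ denoting translation,
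\begin{equation}\label{eq:hydro}
\frac1N\sum_{j=1}^NH(j/N)\,\E\,g\bigl(\tau_{je_1}\eta(Ns)\bigr)\longrightarrow\int_0^1H(u)\,\nu_{r_s(u)}(g)\,du .
\end{equation}
This is the classical conservation of local equilibrium \cite{Re,La}. For smooth solutions it follows from Yau's relative entropy method \cite{Y}, \cite[Ch.~6]{KL}, which requires only that the support of $p$ generate $\Z^d$.

\subsection{Compression of second class particles}

\begin{theorem}[Non-Gibbsianness]\label{th:gibbs}
For every $d\ge1$, every $n\ge2$ and all $0<\rho_1<\cdots<\rho_n<1$, the measure $\mu_n$ is not decoupled. In particular it is neither Gibbs nor hidden Gibbs.
\end{theorem}

The proof sends a dilute cloud of second class particles into a compressive wave. If $\mu_n$ were decoupled, the compression would increase the relative entropy with respect to $\mu_n$. Markov evolution cannot do this.

\begin{proof}
Merging species preserves stationarity and decoupling, so let $n=2$. After a lattice symmetry, assume $m_1>0$. Suppose that $\mu_2$ is decoupled.

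\emph{Step 1: an approximate energy.} Decoupling with $h=1$ shows that all finite patterns have positive probability. It also gives $K_0<\infty$ such that changing one site changes $\log\mu_2(\sigma_Q)$ by at most $K_0$, for every finite set $Q$.

Let $\tilde\sigma$ be $\sigma$ with species $1$ replaced by vacancies, and let $n_1(Q)$ count the sites of species $1$ in $Q$. Put $e_h(\sigma)=-h^{-d}\log\mu_2(\tilde\sigma_{[1,h]^d})$. This is a local function of the level $\mathbf1\{\sigma=2\}$. Tile a large cube $Q$ by cubes of side $h$, apply decoupling repeatedly, and average over the position of the tiling. Uniformly in $\sigma$, we get
\begin{equation}\label{eq:energy}
\Bigl|-\log\mu_2(\sigma_Q)-\sum_{x\in Q}e_h(\tau_x\sigma)\Bigr|\le K_0\,n_1(Q)+\frac{c(h)}{h^d}|Q|+o(|Q|).
\end{equation}

\emph{Step 2: a compressive wave.} Choose a smooth $1$-periodic $r$ with values in $[1/4,3/4]$, such that $-1\le r'\le1/2$ everywhere and $r'=1/2$ on $[0,1/2]$. For small $\delta>0$ set $s=(1-\delta)/m_1$. Then $\delta\le J\le3$, with $J=\delta$ on $[0,1/2]$. Hence
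\begin{equation}\label{eq:J}
\int_0^1\log\frac1{J(a)}\,da\ge\frac12\log\frac1{3\delta}.
\end{equation}
In \eqref{eq:char} we have $du=J(a)\,da$. Since $J-1$ is a multiple of $r'$, every continuous function $\Psi$ satisfies
\begin{equation}\label{eq:cons}
\int_0^1\Psi(r_s(u))\,du=\int_0^1\Psi(r(a))\,da .
\end{equation}

Let $\pi$ be the product measure in which site $x$ has species $2$ with probability $r(x_1/N)$ and species $1$ with probability $\eps$. Its two levels have profiles $r$ and $r+\eps$. At time $Ns$ these become $r_s(u)$ and $r_s(u+2m_1s\eps)+\eps$. So species $1$ has the profile
\[
q(u)=\eps+r_s(u+2m_1s\eps)-r_s(u)=\frac{\eps}{J(a)}+O_\delta(\eps^2).
\]
Thus $\int_0^1q=\eps$, and
\begin{equation}\label{eq:qlog}
\int_0^1q\log q\,du=\eps\log\eps+\eps\int_0^1\log\frac1{J(a)}\,da+o(\eps).
\end{equation}

\emph{Step 3: comparison of entropies.} Write $\mathrm{Ent}$ for relative entropy, and $\mathrm{Ent}_Q$ for its restriction to $Q$. Let $\pi^Q$ agree with $\pi$ on $Q$ and have the conditional law of $\mu_2$ outside $Q$. Let $\pi^Q_s$ be its evolution at time $Ns$. Since $\mu_2$ is stationary,
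\begin{equation}\label{eq:dp}
\mathrm{Ent}_Q(\pi_s^Q|\mu_2)\le\mathrm{Ent}(\pi^Q|\mu_2)=\mathrm{Ent}_Q(\pi|\mu_2).
\end{equation}
Divide by $|Q|$, let $Q\uparrow\Z^d$, and then let $N\to\infty$. For fixed $N$, local expectations under $\pi_s^Q$ far from the boundary of $Q$ approach those of the process started from $\pi$. This is the finite speed of propagation. So \eqref{eq:hydro} applies to both levels.

Put
\begin{gather*}
I(r,q)=r\log r+q\log q+(1-r-q)\log(1-r-q),\\
\Psi_h(r)=I(r,0)+\nu_r(e_h).
\end{gather*}
For $r\in[1/4,3/4]$ and $0\le q\le1/8$ we have $|I(r,q)-I(r,0)-q\log q|\le4q$. By \eqref{eq:energy}, the right side of \eqref{eq:dp} is in the limit at most
\[
\int_0^1\Psi_h(r(a))\,da+\eps\log\eps+(K_0+4)\eps+\frac{c(h)}{h^d}.
\]

On the left side, the Shannon entropy of $\pi_s^Q$ in $Q$ is at most the sum of its single-site entropies. By the convexity of $I$ and \eqref{eq:hydro}, the limit of this sum per site is at most $-\int_0^1I(r_s,q)\,du$. Using \eqref{eq:energy} and \eqref{eq:hydro} again, the left side is in the limit at least
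\[
\int_0^1\Psi_h(r_s(u))\,du+\int_0^1q\log q\,du-(K_0+4)\eps-\frac{c(h)}{h^d}.
\]

The integrals of $\Psi_h$ cancel by \eqref{eq:cons}. Let $h\to\infty$, insert \eqref{eq:qlog}, divide by $\eps$, and let $\eps\to0$. With \eqref{eq:J} this gives
\[
\frac12\log\frac1{3\delta}\le2(K_0+4),
\]
which is false for small $\delta$.
\end{proof}

\subsection{Tensor networks}
A \emph{finite positive tensor} assigns a strictly positive weight to a species together with $2d$ edge variables from a finite set. It gives a weight to each configuration on a torus, by multiplying over the sites and summing over the edge variables. For $d=1$ this weight is $\operatorname{Tr}(X_{\sigma_1}\cdots X_{\sigma_L})$, where the $X_\alpha$ are finite matrices with positive entries.

\begin{corollary}\label{co:tensor}
Let $n\ge2$. Consider a sequence of sectors on growing cubic tori, in which the densities of all species and of the vacancies have positive limits. No finite positive tensor gives weights proportional to stationary probabilities in all of these sectors.
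\end{corollary}

\begin{proof}
Suppose that one does. Attach to each site its species and its $d$ forward edge variables. The joint law is a finite-range Gibbs measure conditioned on the numbers of each species. By the equivalence of ensembles \cite{Ge}, every local limit point is a translation invariant Gibbs measure for the same interaction plus chemical potentials. By Remark~\ref{re:torus}, its single-site image is $\mu_n$. This contradicts Theorem~\ref{th:gibbs}.
\end{proof}

\section{Concluding remarks}\label{sec:cr}

We close with two limitations of these results.

(i) For non-axial kernels, Corollary~\ref{co:lr} requires many species, and we have not identified a scaling limit. We expect \eqref{eq:sinf} to persist, with a level-dependent diffusion matrix and a renormalized noise. Even in Example~\ref{ex:nn} we have no closed expression for the amplitude $\kappa$, and Corollary~\ref{co:wake} describes the wake only after local averaging.

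(ii) Corollary~\ref{co:tensor} does not exclude tensors with zero or signed entries, or infinite-dimensional auxiliary spaces such as the Fock spaces of \cite{KOS}. Whether a formula of that kind exists for $d\ge2$ remains open. Any such formula has to reproduce the algebraic correlations found here, in contrast with the exponential decay on the nearest-neighbor chain \cite{DJLS}.

\end{document}
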